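\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[A counterexample to the Neumann--Praeger conjecture]{A counterexample to the Neumann--Praeger conjecture, and infinite Kronecker towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Neumann and Praeger conjectured that if a normal subgroup $G$ of index $n$ in a finite group $A$ is covered by the $A$-conjugates of a subgroup $U\le G$, then $|G:U|$ is bounded in terms of $n$. We disprove this, with $A$ soluble of odd order and $A/G$ a fixed cyclic group. We deduce that over every number field there is an infinite tower of Kronecker equivalent extensions, and that there are transitive permutation groups of unbounded degree whose derangement graphs have bounded chromatic number.
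\end{abstract}

\maketitle

\section{Introduction}

A finite group is not the union of the conjugates of a proper subgroup. The following conjecture asks whether an approximate form of this fact survives when boundedly many outer automorphisms are allowed. It is Problem~11.71 of the Kourovka Notebook \cite{Kou} (see also \cite{P}), and it is one of the questions motivating the study of weak normal coverings by Bubboloni, Spiga and Weigel \cite{BSW}.

\begin{conjecture}[Neumann--Praeger]
There is a function $f$ with the following property. If $A$ is a finite group, $U\le G\unlhd A$, $|A:G|=n$ and $G=\bigcup_{a\in A}U^a$, then $|G:U|\le f(n)$.
\end{conjecture}

The conjecture comes from number theory. The \emph{Kronecker set} of an extension $F/k$ of number fields is the set of primes of $k$ having a prime divisor of residue degree one in $F$. Two extensions of $k$ are \emph{Kronecker equivalent} if their Kronecker sets differ by finitely many primes (Jehne \cite{J}). The arithmetic form of the conjecture says that the degree of a field Kronecker equivalent to $F$ is bounded in terms of $[F:k]$.

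\subsection*{Previous results}
The conjecture holds for $n=2$ by Saxl \cite{Sa}. Praeger \cite{P} bounded $|G:U|$ in terms of $n$ and the number of $A$-chief factors of $G$; the proof was corrected by Fusari, Harper and Spiga \cite{FHS}.

The \emph{derangement graph} of a permutation group is its Cayley graph with respect to the fixed-point-free elements. Meagher, Razafimahatratra and Spiga \cite[Question~6.1]{MRS} asked whether the degree of a transitive group is bounded in terms of the clique number of this graph. The answer is yes for innately transitive groups (Fusari, Previtali and Spiga \cite{FPS}). It is also yes for clique number at most $3$ (Cazzola, Gogniat and Spiga \cite{CGS}), which gives the case $n=3$ above. Anzanello and Spiga \cite{AS} proved that a positive answer in general is equivalent to the Neumann--Praeger conjecture. Harper \cite[\S3.6]{H} gives a recent account of the conjecture.

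Some profinite groups are known to be covered by the conjugates of \emph{several} closed subgroups of infinite index. An example is $D^\times/Z(D^\times)$ for a noncommutative $p$-adic division algebra $D$; see B\"oge, Jarden and Lubotzky \cite{BJL}. There the subgroups are not all equivalent under automorphisms, so the conjecture is unaffected.

\subsection*{New results}
We show that the conjecture is false.

\begin{theorem}\label{thm:main}
There are an integer $n$ and a sequence of surjections
\[A_0\longleftarrow A_1\longleftarrow A_2\longleftarrow\cdots\]
of finite soluble groups of odd order, with subgroups $U_i\le G_i:=\ker(A_i\to A_0)$, such that:
\begin{enumerate}
\item[(a)] $A_0$ is cyclic of order $n$;
\item[(b)] $G_i=\bigcup_{a\in A_i}U_i^a$ for every $i$;
\item[(c)] $|G_i:U_i|\to\infty$;
\item[(d)] each map $A_{i+1}\to A_i$ splits, has kernel of prime power order, and sends $U_{i+1}$ into $U_i$.
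\end{enumerate}
\end{theorem}

Part (d) gives more than fields of unbounded degree: they can be chosen to form a single tower.

\begin{theorem}\label{thm:fields}
Let $n$ be as in Theorem~\ref{thm:main}. For every cyclic extension $F/k$ of number fields of degree $n$, there is an infinite tower of number fields
\[F=F_0\subsetneq F_1\subsetneq F_2\subsetneq\cdots\]
all Kronecker equivalent over $k$. In particular, for a certain fixed integer $m$, there are irreducible polynomials in $\Z[X]$ of arbitrarily large degree, each having a root modulo all but finitely many primes $p\equiv1\pmod m$.
\end{theorem}

\begin{corollary}\label{cor:graphs}
There are transitive soluble permutation groups of arbitrarily large degree whose derangement graphs have chromatic number at most $n$. Hence \cite[Question~6.1]{MRS} has a negative answer.
\end{corollary}

Our $n$ is explicit but enormous: one can take $n=(3^d-1)(3^{d+2}-1)/4$ with $d=2^{10000}+1$. The orders of the $G_i$ involve unboundedly many primes, and we do not settle the conjecture restricted to $p$-groups $G$. The classification of finite simple groups is not used.

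\subsection*{Idea of the proof}
Condition (b) says that every element of $G_i$ fixes a point of $A_i/U_i$. The classical way to enlarge such an action, as in Jehne's examples, is to adjoin a module covered by the conjugates of a submodule. This needs elements with many fixed points, and it uses them up. But an element acting without eigenvalue $1$ on the new layer keeps its fixed point at no cost. We therefore maintain a character of the point stabilizer and twist every new layer by it. Only elements in its kernel then need a supply of fixed points.

The construction proceeds in rounds, each using a new prime $\ell$. Covering a free $\Z/\ell^{2s}$-module reproduces the $\ell$-adic part of the supply that was used, and elements divisible by $\ell^s$ leave half of that part unused. A new character detects the other elements, so the unused halves can be saved. In this way a round turns about $s^2$ units of supply into about $s^3$ units, which pays for the next round.

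The tools are standard: the Kaloujnine--Krasner embedding, a random construction, the indicator polynomial from the Chevalley--Warning theorem, and Hensel's lemma.

\section{Positions and moves}

Groups act on modules from the left. Elements of $V\rtimes N$ are written $vx$.

\subsection{Moves}
A \emph{position} is a triple $(N,H,S)$, where $N$ is a finite group, $H\le N$ and $S\subseteq H$. A \emph{move} from $(N,H,S)$ to $(N',H',S')$ consists of finite groups $B\le A$ and surjections $\alpha:A\to N$ and $\beta:B\to N'$ such that
\begin{enumerate}
\item[(M1)] $\beta^{-1}(H')\le\alpha^{-1}(H)$;
\item[(M2)] every element of $\alpha^{-1}(S)$ is conjugate in $A$ to an element of $\beta^{-1}(S')$.
\end{enumerate}
It is a \emph{$p$-move} if $\ker\alpha$ is a $p$-group, and it is \emph{split} if $\alpha$ splits.

The following \emph{elementary moves} have $A=N$:
\begin{itemize}
\item replace $N$ by a subgroup containing $H$;
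\item enlarge $S$ within $H$, or replace elements of $S$ by $N$-conjugates lying in $H$;
\item factor out a normal subgroup of $N$ contained in $H$.
\end{itemize}

\begin{lemma}\label{lem:compose}
Let $(A,B,\alpha,\beta)$ be a move from $(N,H,S)$ to $(N',H',S')$, and $(A',B',\alpha',\beta')$ a move from $(N',H',S')$ to $(N'',H'',S'')$. Then there are a surjection $\pi:\tilde A\to A$ and a move $(\tilde A,B'',\alpha\pi,\beta'')$ from $(N,H,S)$ to $(N'',H'',S'')$ with
\[\pi\bigl(\beta''^{-1}(H'')\bigr)\le\beta^{-1}(H').\]
The kernel of $\pi$ is a direct power of $\ker\alpha'$, and $\pi$ splits if $\alpha'$ does. In particular, $p$-moves and split moves are each closed under composition.
\end{lemma}

\begin{proof}
Let $\tilde B=\{(b,a')\in B\times A':\beta(b)=\alpha'(a')\}$. It maps onto $A'$ and onto $B$. The second map has kernel $\ker\alpha'$ and splits if $\alpha'$ does.

A transversal of $B$ in $A$ containing $1$ gives the Kaloujnine--Krasner embedding $A\le B\wr\operatorname{Sym}(A/B)$. In it, each $b\in B$ fixes the trivial coset and has coordinate $b$ there. Let $\tilde A$ be the preimage of $A$ in $\tilde B\wr\operatorname{Sym}(A/B)$, and let $\pi:\tilde A\to A$ be the projection. The claims about its kernel and splitting are clear.

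The coordinate at the trivial coset is a surjective homomorphism $\pi^{-1}(B)\to\tilde B$. It yields a surjection $\gamma:\pi^{-1}(B)\to A'$ with $\alpha'\gamma=\beta\pi$. Put $B''=\gamma^{-1}(B')$ and $\beta''=\beta'\gamma$. Then
\[\beta''^{-1}(H'')\le(\alpha'\gamma)^{-1}(H')=\pi^{-1}\beta^{-1}(H')\le(\alpha\pi)^{-1}(H).\]
An element of $(\alpha\pi)^{-1}(S)$ is conjugate to some $x\in\pi^{-1}\beta^{-1}(S')$. Then $\gamma(x)\in\alpha'^{-1}(S')$. Since $\gamma$ is onto, a conjugate of $x$ lies in $\beta''^{-1}(S'')$.
\end{proof}

\begin{lemma}\label{lem:module}
Let $(N,H,S)$ be a position and $H\le N_1\le N$. Let $M$ be an $N$-module of $p$-power order and $\phi:M\to V$ a surjection of $N_1$-modules. Let $V_0\le V$ be an $H$-submodule and $S'\subseteq V_0\rtimes H$. Suppose that for every $h\in S$ and $m\in M$ there are
\begin{equation}\label{eq:cond}
g\in C_N(h)\quad\text{and}\quad v\in\phi(gm)+(1-h)V\qquad\text{with } vh\in S'.
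\end{equation}
Then there is a split $p$-move from $(N,H,S)$ to $(V\rtimes N_1,V_0\rtimes H,S')$.
\end{lemma}

\begin{proof}
Take $A=M\rtimes N$, $B=M\rtimes N_1$ and $\beta(mx)=\phi(m)x$. Conjugating $mh$ by $g$ and then by $m'\in M$ gives $(gm+(1-h)m')h$. For suitable $m'$ its image under $\beta$ is $vh$.
\end{proof}

\subsection{Positions over a cyclic group}
Let $C$ be a cyclic group. Suppose that $N$ is equipped with a homomorphism $\lambda:N\to C$ with $\lambda(H)=C$, and that $1\in L\subseteq H\cap\ker\lambda$. We write
\[[N,H,L]=\bigl(N,\ H,\ L\cup(H\setminus\ker\lambda)\bigr)\]
and call this a \emph{position over $C$}. Elements of $L$ are \emph{live}, and elements of $H\setminus\ker\lambda$ are \emph{settled}. Groups built from $N$ inherit $\lambda$ in the obvious way.

When Lemma~\ref{lem:module} is applied to positions over $C$, condition \eqref{eq:cond} holds for a settled $h$ as soon as
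\begin{equation}\label{eq:settled}
V_0+(1-h)V=V .
\end{equation}
Indeed, take $g=1$ and note that all elements of $V_0h$ are settled.

\begin{lemma}\label{lem:tensor}
Let $[N,H,\{1\}]$ be a position over $C$ and $H\le N_1\le N$. Let $M,V$ be finite $\F_3N$-modules and $\Phi:M\to\F_3$ a nonzero $N_1$-invariant functional. Suppose that $(1-h)V=V$ for all settled $h$. Suppose also that every subspace of $M$ of dimension at most $\dim V$ is carried into $\ker\Phi$ by some element of $N$. Then there is a split $3$-move from $[N,H,\{1\}]$ to $[V\rtimes N_1,H,\{1\}]$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:module} to $\Phi\otimes1:M\otimes V\to V$, with $V_0=0$. For $h=1$, write an element of $M\otimes V$ as $\sum m_i\otimes v_i$ with $(v_i)$ a basis of $V$. Then choose $g\in N$ with $\Phi(gm_i)=0$ for all $i$.
\end{proof}

\subsection{The group $\Delta(R)$}
For a commutative ring $R$, let $\Delta(R)$ be the group of pairs $(a,f)$, where $a\in R$ and $f=f_0+f_1X+f_2X^2\in R[X]$, with product
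\[(a,f)(a',f')=\bigl(a+a',\ f(X+a')+f'(X)\bigr).\]
For $u\in R$ the map
\[\delta_u(a,\ f_0+f_1X+f_2X^2)=(ua,\ u^3f_0+u^2f_1X+uf_2X^2)\]
is an endomorphism, and $\delta_u\delta_v=\delta_{uv}$. Subgroups of $R^\times$ act on $\Delta(R)$ and its direct powers through $\delta$.

If a group $N$ acts on $\Delta(R)$ through a homomorphism $\kappa:N\to R^\times$, then
\begin{equation}\label{eq:twosteps}
\Delta(R)\rtimes N=V_2\rtimes(V_1\rtimes N),\qquad V_1=R,\quad V_2=R^3.
\end{equation}
Here $V_1=\{(a,0)\}$ and $V_2=\{(0,f)\}$, and the actions on both modules are $R$-linear. An element $x\in N$ acts on each of them diagonally, with entries among $\kappa(x),\kappa(x)^2,\kappa(x)^3$.

\section{Reduction to one round}

For $e$ coprime to $6$, let $\K_e=\F_3(\zeta_e)$ and let $C_e\le\K_e^\times$ have order $e$. Define a position over $C_e$ by
\[\mathcal S(e,D)=[\Delta(\K_e)^D\rtimes C_e,\ C_e,\ \{1\}].\]
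Sections~\ref{sec:universal}--\ref{sec:round} prove the following.

\begin{proposition}\label{prop:round}
Let $e$ be coprime to $6$ and let $\ell\ge5$ be a prime not dividing $e$. Put $t=20(e\ell)^2$ and $b=t^{16}$, and let $s\ge2$. Then there are a position $\mathcal Q$, an $\ell$-move from $\mathcal S(e,50bs^2)$ to $\mathcal Q$, and a split $3$-move from $\mathcal Q$ to
\[\mathcal S\bigl(e\ell,\ \lceil s/3\rceil\,\lfloor s^2/(2b)\rfloor\bigr).\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\ell_0<\ell_1<\cdots$ be the primes $\ge5$. Put
\[e_j=\ell_0\cdots\ell_{j-1},\qquad b_j=(20e_{j+1}^2)^{16},\qquad s_j=2^{100(j+7)^2},\qquad D_j=50b_js_j^2,\]
with $e_0=1$. Bertrand's postulate gives $\ell_j\le2^{j+3}$, and hence $b_j\le2^{16(j+5)^2}$. With $x=j+7\ge7$ we obtain
\[\lceil s_j/3\rceil\lfloor s_j^2/(2b_j)\rfloor\ge\frac{s_j^3}{12b_j}\ge2^{284x^2-4}\ge2^{6+16x^2+200(x+1)^2}\ge D_{j+1}.\]
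Surplus direct factors can be discarded by an elementary move. So Proposition~\ref{prop:round} leads from $\mathcal S(e_j,D_j)$ to $\mathcal S(e_{j+1},D_{j+1})$ by an $\ell_j$-move followed by a split $3$-move. The $\ell_j$-move is also split, by the Schur--Zassenhaus theorem, since the group in $\mathcal S(e_j,D_j)$ has order coprime to $\ell_j$.

To start, take an odd $d>3D_0$. The numbers $n_1=(3^d-1)/2$ and $n_2=(3^{d+2}-1)/2$ are odd and coprime. Let $A_0$ be the direct product of the groups of squares in $\F_{3^d}^\times$ and $\F_{3^{d+2}}^\times$. It is cyclic of order $n=n_1n_2$. Since $-1$ is a nonsquare in both fields, each factor is transitive on the $\F_3$-hyperplanes of its field.

Apply Lemma~\ref{lem:tensor} twice with $C=1$, taking for $M$ the two fields in turn. Each time, $\Phi$ is any nonzero functional and $N_1$ is obtained by omitting the cyclic factor just used. For $V$ take first $V_1^{D_0}$ and then $V_2^{D_0}$, as in \eqref{eq:twosteps} with $R=\F_3$ and $\kappa=1$. This gives a split $3$-move from $(A_0,1,\{1\})$ to $\mathcal S(1,D_0)$.

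We now have an infinite sequence of split moves, each a $p$-move for an odd prime $p$. Compose them successively by Lemma~\ref{lem:compose}. Let $(A_i,B_i,\alpha_i,\beta_i)$ be the composite of the first $i$ moves, ending at $(N_i,H_i,S_i)$. Put $U_i=\beta_i^{-1}(H_i)$ and $U_0=1$.

Since $G_i=\alpha_i^{-1}(1)$, condition (M1) gives $U_i\le G_i$ and (M2) gives (b). Lemma~\ref{lem:compose} gives (d), and so each $A_i$ is soluble of odd order. Finally, $|A_i:U_i|$ is nondecreasing by (d), and for $i=2j+1$ it is at least $|N_i:H_i|\ge3^{D_j}$. This proves (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fields}]
We use Shafarevich's theorem that every finite split embedding problem with nilpotent kernel over a global field has a proper solution \cite[Theorem~14]{SW}. By (d), it gives Galois extensions $F=\Omega_0\subseteq\Omega_1\subseteq\cdots$ of $k$ with compatible isomorphisms $\operatorname{Gal}(\Omega_i/k)\cong A_i$. The fixed fields $\Omega_i^{U_i}$ form an increasing tower of unbounded degree.

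A prime of $k$ unramified in $\Omega_i$ has a divisor of degree one in the fixed field of a subgroup exactly when its Frobenius class meets that subgroup. By (b), a conjugacy class of $A_i$ meets $U_i$ if and only if it meets $G_i$. So $\Omega_i^{U_i}$ is Kronecker equivalent to $\Omega_i^{G_i}=F$. Deleting repetitions gives the tower $(F_i)$.

For the last assertion, take a prime $m\equiv1\pmod n$ and let $F\subseteq\mathbb Q(\zeta_m)$ have degree $n$ over $k=\mathbb Q$. Every prime $p\equiv1\pmod m$ splits completely in $F$. Now take the minimal polynomials of integral primitive elements of the $F_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:graphs}]
In the permutation group induced by $A_i$ on $A_i/U_i$, the image of $G_i$ has index $n$ and contains no derangement. Its $n$ cosets are therefore independent sets in the derangement graph.
\end{proof}

\section{A small group with a universal orbit of linear maps}\label{sec:universal}

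The next result lets a group of one characteristic cover modules of another. It is important that the number $t^{16}$ of factors grows only polynomially.

\begin{proposition}\label{prop:universal}
Let $K$ be a finite field of odd characteristic $p$, let $C\le K^\times$, let $r\ne p$ be a prime, and let $J$ be a finite $\F_rC$-module. Let $t\ge\max(10,p,r,\dim J)$ be an integer. Then there are a $C$-invariant subgroup $\Gamma\le\Delta(K)^{t^{16}}$, a nonzero $\Z[\Gamma\rtimes C]$-lattice $\hat M$, and a $C$-homomorphism $\Phi:M=\hat M/r\hat M\to J$ with the following property.

For every subspace $M'\le M$ of dimension at most $t$ and every linear map $\xi:M'\to J$, there is $g\in\Gamma$ such that $\Phi(gm)=\xi(m)$ for all $m\in M'$.
\end{proposition}

\begin{proof}
Let $O=K^{t^8}$. Let $\varepsilon$ run over the linear forms $x_i+x_j$ on $O$ with $i\le j$; there are at most $t^{16}$ of them. Let $\Gamma$ consist of the tuples $(\varepsilon(a),f_\varepsilon)_\varepsilon$ of elements of $\Delta(K)$, with $a\in O$ and the $f_\varepsilon$ arbitrary. The group $\Gamma\rtimes C$ acts on $O\times K$: such a tuple and an element $c\in C$ act respectively by
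\[(x,y)\mapsto\Bigl(x+a,\ y+\sum_\varepsilon f_\varepsilon(\varepsilon(x))\Bigr),\qquad (x,y)\mapsto(cx,c^3y).\]
Since $p$ is odd, every quadratic form on $O$ occurs as $\sum f_\varepsilon\circ\varepsilon$.

Let $\hat M$ consist of the functions $O\times K\to\Z$ with sum zero on each fibre $\{x\}\times K$. Let $P$ be the space of functions $K\to\F_r$ with sum zero. An element $m\in M$ is then a family $(m_x)_{x\in O}$ in $P$. We shall take
\[\Phi(m)=\sum_{x\in O}\Phi_x(m_x),\qquad\Phi_x\in\Hom(P,J).\]
This is $C$-equivariant if $\Phi_{cx}=c\,\Phi_xc^{-1}$ for all $c$ and $x$, where $C$ acts on $P$ through its action $y\mapsto c^3y$ on $K$.

\smallskip
\emph{Step 1: the choice of $\Phi$.} A \emph{pattern} consists of
\begin{itemize}
\item a $K$-subspace $O_2\le O$ of dimension at most $t^4$;
\item a subset $I\subseteq O_2$ with $|I|\le2t^3$;
\item for each $x\in I$, a linear map $\eta_x$ from a subspace of $P$ of dimension at most $t$ to $J$.
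\end{itemize}
It \emph{occurs at} $a\in O$ if $\Phi_{a+x}$ extends $\eta_x$ for $x\in I$, and $\Phi_{a+x}=0$ for $x\in O_2\setminus I$. We claim that for some equivariant $\Phi$ every pattern occurs somewhere.

Put $\Phi_0=0$ and $\epsilon=|K|^{-t^4}$. The group $C$ acts freely on $O\setminus\{0\}$. Independently for one point $x$ in each orbit, take $\Phi_x$ uniformly random with probability $\epsilon$, and zero otherwise. Extend equivariantly.

Fix a pattern. If $a\notin O_2$, the points of $a+O_2$ are nonzero and lie in distinct $C$-orbits. So the pattern occurs at $a$ with probability at least
\[(1-\epsilon)^{1/\epsilon}\,(\epsilon\, r^{-t^2})^{2t^3}\ge|K|^{-3t^7},\]
where we used $r^{t^2}\le|K|^{t^3}$. For points $a$ spanning distinct lines of $O/O_2$, these events involve disjoint sets of orbits and are independent. There are at least $|K|^{t^8-t^4-1}$ such lines. Hence the pattern occurs nowhere with probability at most $\exp(-|K|^{t^7})$. The number of patterns is at most
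\[|K|^{t^{12}}\bigl(1+|K|^{t^8}r^{t(|K|+t)}\bigr)^{2t^3}\le\exp(t^{13}|K|).\]
As $t^{13}|K|<|K|^{t^7}$, the claim follows. Fix such a $\Phi$.

\smallskip
\emph{Step 2: a pattern adapted to $M'$ and $\xi$.} For a subspace $O'\le O$ put
\[M'(O')=\{m\in M':m_x=0\text{ for all }x\notin O'\}.\]
Start with $O_1=0$. As long as possible, enlarge $O_1$ by at most $t^3$ dimensions so that $M'(O_1)$ grows. At the end, writing $M''=M'(O_1)$, we have $\dim O_1\le t^3\dim M''$ and
\begin{equation}\label{eq:stable}
M'(O')=M''\quad\text{whenever }O_1\le O'\text{ and }\dim(O'/O_1)\le t^3.
\end{equation}
Put $\mathcal A=\Hom(M'/M'',J)$, $d=\dim\mathcal A$ and $\nu=d(r-1)\le t^3$. Then $\dim O_1+\nu\le t^4$, because $\nu=0$ if $M''=M'$.

Choose $I_0\subseteq O_1$ with $|I_0|\le t$ such that $m\mapsto(m_x)_{x\in I_0}$ is injective on $M''$. There are then linear maps $\eta_x:\{m_x:m\in M''\}\to J$, for $x\in I_0$, with
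\begin{equation}\label{eq:sparse}
\sum_{x\in I_0}\eta_x(m_x)=\xi(m)\qquad(m\in M'').
\end{equation}

Let $\E=\F_r(\zeta_p)$, and extend linear maps $\E$-linearly when needed. Fix a nontrivial additive character $\chi:K\to\E^\times$. The functions $\chi_k(y)=\chi(ky)$, for $k\in K^\times$, form a basis of $P\otimes\E$. For $m\in M'$ write
\[m_x=\sum_{k\in K^\times}\pi_{x,k}(m)\chi_k.\]
If $x\notin O_1$ and $j\in J\otimes\E$, the map $j\pi_{x,k}:m\mapsto\pi_{x,k}(m)j$ belongs to $\mathcal A\otimes\E$. For $O'$ as in \eqref{eq:stable}, the map $M'/M''\to\bigoplus_{x\notin O'}P$ is injective, and it remains so after tensoring with $\E$. Therefore
\begin{equation}\label{eq:span}
\text{the elements $j\pi_{x,k}$ with $x\notin O'$ span $\mathcal A\otimes\E$.}
\end{equation}

Let $X_1,\dots,X_d$ be coordinates on $\mathcal A$. For $v_1,\dots,v_\nu\in\mathcal A\otimes\E$, let $\Pi(v_1,\dots,v_\nu)$ be the coefficient of $z_1\cdots z_\nu$ in
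\[\prod_{i=1}^dX_i(z_1v_1+\dots+z_\nu v_\nu)^{r-1}.\]
The form $\Pi$ is multilinear. It is nonzero, since its value is $((r-1)!)^d$ when each basis vector occurs $r-1$ times. By \eqref{eq:span} we can therefore choose, one at a time,
\[v_i=j_i\pi_{x_i,k_i},\qquad x_i\notin\langle O_1,x_1,\dots,x_{i-1}\rangle\qquad(1\le i\le\nu),\]
keeping the form nonzero in the remaining variables. In the end $\Pi(v_1,\dots,v_\nu)\ne0$.

The values of $\chi_{k_i}$ span $\E$ over $\F_r$. So its coordinate functions, in a basis of $\E$, are linearly independent elements of $P$. On their span, which has dimension less than $p$, define $\eta_{x_i}$ by $\eta_{x_i}(\chi_{k_i})=j_i$.

With $O_2=\langle O_1,x_1,\dots,x_\nu\rangle$ and $I=I_0\cup\{x_1,\dots,x_\nu\}$ we have a pattern. Let it occur at $a$.

\smallskip
\emph{Step 3: the choice of $g$.} For a bilinear form $\omega$ on $O/O_1$, let $g_\omega\in\Gamma$ act by $(x,y)\mapsto(x+a,\,y-\omega(x,x))$. On $M'$ we have $\Phi\circ g_\omega=\xi_0+F(\omega)$, where
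\[\xi_0(m)=\sum_{x\in O_1}\Phi_{a+x}(m_x),\qquad
F(\omega)=\sum_{x\notin O_1}\sum_{k\in K^\times}\chi(k\omega(x,x))\,\Phi_{a+x}(\chi_k)\,\pi_{x,k}.\]
Here $F(\omega)\in\mathcal A$, and $w:=\xi-\xi_0\in\mathcal A$ by \eqref{eq:sparse}. We need $F(\omega)=w$ for some $\omega$. This is trivial if $d=0$. In general, the indicator function of this condition is
\begin{equation}\label{eq:indicator}
\prod_{i=1}^d\Bigl(1-X_i(F(\omega)-w)^{r-1}\Bigr).
\end{equation}

Expand \eqref{eq:indicator} in the linearly independent characters $\omega\mapsto\chi(\omega(\tau))$, where $\tau\in(O/O_1)^{\otimes2}$. Consider the coefficient of $\tau=\sum_ik_i\,\bar x_i\otimes\bar x_i$. A contribution to it comes from at most $\nu$ pairs $(x,k)$, possibly repeated, with $x\notin O_1$, $\Phi_{a+x}\ne0$ and $\sum k\,\bar x\otimes\bar x=\tau$.

The tensor $\tau$ has rank $\nu$ and column space $O_2/O_1$. So there are exactly $\nu$ pairs, and their vectors $\bar x$ form a basis of $O_2/O_1$. The only points $x\in O_2\setminus O_1$ at which $\Phi_{a+x}$ can be nonzero are the $x_i$. Hence the pairs are precisely the $(x_i,k_i)$, and the coefficient is $(-1)^d\Pi(v_1,\dots,v_\nu)\ne0$. Thus \eqref{eq:indicator} is not identically zero, as required.
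\end{proof}

\section{Covering $\ell$-adic modules}

From now on $e,\ell,t,b,s$ are as in Proposition~\ref{prop:round}, and $C=C_e$. Let $\OO$ be the ring of integers of the unramified extension $\mathbb Q_\ell(\zeta_e)$. Put $R_f=\OO/\ell^f\OO$, $\F=R_1$ and $q=|\F|$.

Fix an embedding $C\le\OO^\times$, and let $R_f(i)$ denote $R_f$ with $c\in C$ acting as multiplication by $c^i$. Since $e$ is coprime to $6\ell$,
\begin{equation}\label{eq:units}
c^i-1\text{ is a unit of $\OO$ for }1\ne c\in C\text{ and }i\in\{-1,1,2,3\}.
\end{equation}

\subsection{The basic lattice}
Let $\OO'$ be the unramified extension of $\OO$ of degree $6e$, with residue field $\F'$. Let $C$ act faithfully on $\OO'$ by Galois automorphisms over $\OO$, written $z\mapsto{}^cz$. By the normal basis theorem,
\[\Theta=\{z\in\OO':{}^cz=cz\text{ for all }c\in C\}\]
is a direct summand of $\OO'$ of rank $6$ over $\OO$. Choose $\theta\in\Theta$ whose reduction $\bar\theta$ is not in $\F$. As $C$-modules, $\Theta/\ell^f\Theta\cong R_f(1)^6$ and $\OO\theta/\ell^f\OO\theta\cong R_f(1)$.

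Apply Proposition~\ref{prop:universal} with $K=\K_e$, $r=\ell$ and $J=\Hom_\F(\F',\F)$, which has dimension at most $6e^2$ over $\F_\ell$. We obtain $\Gamma\le\Delta(\K_e)^b$, $\hat M$ and $\Phi$. Put
\[\Lambda=\hat M\otimes_\Z\OO',\qquad\bar\Lambda=\Lambda/\ell\Lambda=M\otimes_{\F_\ell}\F'.\]
The group $(\Gamma\times\Theta)\rtimes C$ acts $\OO$-linearly on $\Lambda$. Here $\Gamma$ acts on the first factor, $C$ acts on both factors, and $u\in\Theta$ acts as multiplication by $\exp(\ell u)$.

The $\F$-linear functional $\bar\phi(m\otimes z)=\Phi(m)(z)$ on $\bar\Lambda$ is $C$-invariant. Lift it and average over $C$ to get a $C$-invariant $\OO$-linear functional $\phi:\Lambda\to\OO$.

An $\F$-subspace $\bar{\mathcal L}\le\bar\Lambda$ of dimension at most $3$ lies in $M'\otimes\F'$ for some $M'\le M$ of dimension at most $18e^2\le t$. The $\F$-linear functionals on $M'\otimes\F'$ correspond to the $\F_\ell$-linear maps $M'\to J$. So Proposition~\ref{prop:universal} gives:
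\begin{equation}\label{eq:univ}
\text{every $\F$-linear functional on $\F'\bar{\mathcal L}$ is the restriction of $\bar\phi\circ g$ for some $g\in\Gamma$.}
\end{equation}

\begin{lemma}\label{lem:hensel}\leavevmode
\begin{enumerate}
\item[(a)] For $m_1,m_2,m_3\in\Lambda$ there are $g\in\Gamma$ and $u\in\Theta$ with $\phi(g\exp(\ell u)m_i)=0$ for $i=1,2,3$.
\item[(b)] For $m\in\Lambda\setminus\ell\Lambda$ and $a\in\F^\times$ there are $g\in\Gamma$ and $u\in\OO\theta$ such that $m'=g\exp(\ell u)m$ satisfies $\phi(m')=0$ and $\phi(\theta m')\equiv a\pmod\ell$.
\end{enumerate}
In particular $\phi$ is surjective.
\end{lemma}

\begin{proof}
(a) The $m_i$ lie in an $\OO$-direct summand $\mathcal L$ of $\Lambda$ with a basis $b_1,\dots,b_d$, where $d\le3$. Let $\xi$ be a uniformly random functional on $\F'\bar{\mathcal L}$ vanishing on $\bar{\mathcal L}$. For $0\ne\bar m\in\bar{\mathcal L}$, the space $\bar\Theta\bar m$ has dimension $6$, so $\xi$ vanishes on it with probability at most $q^{-3}$. There are fewer than $q^3$ such $\bar m$. Hence some $\xi$ vanishes on none of these spaces. By \eqref{eq:univ}, choose $g$ with $\bar\phi\circ g=\xi$ on $\F'\bar{\mathcal L}$.

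Consider the map $F:\Theta\to\OO^d$ given by
\[F(u)=\ell^{-1}\bigl(\phi(g\exp(\ell u)b_i)\bigr)_i=F(0)+F_1(u)+\ell F_2(u),\]
where
\[F_1(u)=(\phi(gub_i))_i,\qquad F_2(u)=\sum_{j\ge2}\frac{\ell^{j-2}}{j!}\,(\phi(gu^jb_i))_i.\]
The coefficients $\ell^{j-2}/j!$ lie in $\Z_\ell$ and tend to $0$, so $F_2$ is integral and $1$-Lipschitz. By the choice of $\xi$, the linear map $F_1$ is onto modulo $\ell$. It therefore has an $\OO$-linear right inverse $\iota$. The contraction $w\mapsto-F(0)-\ell F_2(\iota w)$ of $\OO^d$ has a fixed point $w$, and then $F(\iota w)=0$.

(b) The vectors $\bar m$ and $\bar\theta\bar m$ are independent over $\F$. By \eqref{eq:univ}, choose $g$ with $\bar\phi(g\bar m)=0$ and $\bar\phi(g\bar\theta\bar m)=a$. Now repeat the contraction argument with $d=1$, $b_1=m$, and $\OO\theta$ in place of $\Theta$. The congruence holds because $\exp(\ell u)\equiv1\pmod\ell$.
\end{proof}

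\subsection{Adjoining modules}
For positions $\PP,\PP'$ over $C$, write $\PP\Rightarrow\PP'$ if there is an $\ell$-move from $\PP$ to $\PP'$ that is compatible with the maps to $C$, meaning that $\lambda\alpha=\lambda\beta$ on $B$. The proof of Lemma~\ref{lem:compose} shows that $\Rightarrow$ is transitive.

If $C$ acts on a finite group $X$, put
\[X\cdot[N,H,L]=[X\rtimes N,H,L],\]
with $N$ acting on $X$ through $\lambda$. \emph{Live elements centralize $X$.} If $\PP\Rightarrow\PP'$, then $X\cdot\PP\Rightarrow X\cdot\PP'$, as one sees by replacing $A,B$ with $X\rtimes A,X\rtimes B$. We use this without comment to carry along unused direct factors.

\begin{lemma}\label{lem:adjoin}
Let $[N,H,L]$ be a position over $C$. Let $V$ be a free $R_f$-module of rank at most $3$ with an $R_f$-linear action of $N$. Let $V_0$ be an $H$-submodule such that \eqref{eq:settled} holds for all settled $h$.

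Let $f'\ge f-1$ and $j=6$; if $V$ has rank one, $j=1$ is also allowed. Let $\sigma:N\to R_{f'}(1)^j\rtimes C$ be a surjection lifting $\lambda$, with $\sigma(H)=C$, and put $N_1=\sigma^{-1}(C)$. Suppose that each live $h$ satisfies at least one of
\[\textup{(i)}\ \ \sigma(C_N(h))\supseteq R_{f'}(1)^j,\qquad\qquad\textup{(ii)}\ \ (1-h)V\supseteq\ell V.\]
Then $\Gamma\cdot[N,H,L]\Rightarrow[V\rtimes N_1,\ V_0\rtimes H,\ L]$.
\end{lemma}

\begin{proof}
Identify $R_{f'}(1)^j$ with the reduction of $\Theta$ or of $\OO\theta$ modulo $\ell^{f'}$. Since $\ell^{f'}\Theta$ acts trivially on $\Lambda/\ell^f\Lambda$, the group $\Gamma\rtimes N$ acts on $\Lambda/\ell^f\Lambda$, with $N$ acting through $\sigma$. It acts diagonally on $\Lambda\otimes_\OO V$, with $\Gamma$ trivial on $V$. The map $\phi\otimes1:\Lambda\otimes_\OO V\to V$ is a surjection of $N_1$-modules. By Lemma~\ref{lem:module} and \eqref{eq:settled}, it suffices to verify \eqref{eq:cond} for live $h$.

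Write a given element as $m=\sum m_i\otimes v_i$, with $(v_i)$ a basis of $V$. Lemma~\ref{lem:hensel} provides $g\in\Gamma$ and $u$ with $\phi(g\exp(\ell u)m_i)=0$ for all $i$. (For $j=1$ and $m_1\ne0$, use part (b) after dividing $m_1$ by a power of $\ell$.) Note that $g$ centralizes $h$.

In case (i), choose $x\in C_N(h)$ with $\sigma(x)=u\bmod\ell^{f'}$. Then $(\phi\otimes1)(gxm)=0$. In case (ii), we have $(\phi\otimes1)(gm)\in\ell V\subseteq(1-h)V$. In both cases \eqref{eq:cond} holds with $v=0$.
\end{proof}

\begin{corollary}\label{cor:adjoin}
Let $\PP=[N,H,L]$ be a position over $C$ and $f\ge1$.
\begin{enumerate}
\item[(a)] $\Gamma^f\cdot\PP\Rightarrow R_f(1)\cdot\PP$.
\item[(b)] If $V,V_0$ are as in the first paragraph of Lemma~\ref{lem:adjoin}, then
\[\Gamma^{6f-5}\cdot\PP\Rightarrow[V\rtimes N,\ V_0\rtimes H,\ L].\]
\end{enumerate}
\end{corollary}

\begin{proof}
For the position $R_{f-1}(1)^j\cdot\PP$, let $\sigma$ be the projection onto $R_{f-1}(1)^j\rtimes C$. Then (i) holds for all live elements. Taking $j=1$, $V=R_f(1)$ and $V_0=0$ gives
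\[(\Gamma\times R_{f-1}(1))\cdot\PP\Rightarrow R_f(1)\cdot\PP.\]
Since $R_0=0$, part (a) follows by induction. For (b), make $R_{f-1}(1)^6$ from $6(f-1)$ copies of $\Gamma$ using (a), and then apply the lemma with $j=6$.
\end{proof}

\section{Proof of Proposition~\ref{prop:round}}\label{sec:round}

\subsection{Detection}
The first lemma replaces the condition that a homomorphism is nonzero by the condition that a new character takes a unit value.

\begin{lemma}\label{lem:detect}
Let $[N,H,L]$ be a position over $C$. Let $\rho=(\rho_1,\rho_2):N\to R_s^2$ be a homomorphism to the additive group, with $\rho(h)\ne0$ for all $1\ne h\in L$. Then
\begin{equation}\label{eq:detect1}
\Gamma^{6s}\cdot[N,H,L]\Rightarrow\bigl[\Z/\ell\times N,\ \Z/\ell\times H,\ \{(0,1)\}\cup\{(1,h):1\ne h\in L\}\bigr].
\end{equation}
Also, with $Z=\Z/\ell^s$,
\begin{equation}\label{eq:detect2}
\Gamma^{6s}\cdot[N,H,L]\Rightarrow\bigl[Z\times N,\ Z\times H,\ (Z\times\{1\})\cup(Z^\times\times L)\bigr].
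\end{equation}
\end{lemma}

\begin{proof}
Let $x\in N$ act on $V=R_s^3$ by
\[(v_0,v_1,v_2)\mapsto\lambda(x)\bigl(v_0+\rho_1(x)v_1+\rho_2(x)v_2,\ v_1,\ v_2\bigr).\]
Let $v=(\ell^{s-1},0,0)$ and $V_0=R_sv$. We identify the $N$-submodule $V_0$ with $R_1(1)$ so that $v=1$. Condition \eqref{eq:settled} holds by \eqref{eq:units}. So Corollary~\ref{cor:adjoin}(b) leads to $[V\rtimes N,V_0\rtimes H,L]$, using $6s-5$ copies of $\Gamma$.

For $1\ne h\in L$, the nonzero ideal $(\rho_1(h),\rho_2(h))$ contains $\ell^{s-1}$. Hence $v\in(1-h)V$, and $h$ is conjugate to $vh$. Elementary moves now lead to
\[\bigl[V_0\rtimes N,\ V_0\rtimes H,\ \{1\}\cup\{vh:1\ne h\in L\}\bigr].\]

Next let $w\in V_0$ and $x\in N$ act on $V'=\F^2$ by
\[w(z,a)=(z+wa,\ a),\qquad x(z,a)=(z,\ \lambda(x)^{-1}a).\]
Then $xwx^{-1}$ acts as $\lambda(x)w$, so this is an action of $V_0\rtimes N$. It is trivial on $V_0'=\F\times0$, and \eqref{eq:settled} holds for $V',V_0'$ by \eqref{eq:units}. Adjoin $V'$ by Corollary~\ref{cor:adjoin}(b), using one copy of $\Gamma$.

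For each nontrivial live element $vh$ we have $(1-vh)V'=V_0'$. So we may replace $vh$ by its conjugate $v'vh$, where $v'=(1,0)$. Pass to the subgroup $V_0'\times(V_0\rtimes N)$. Then factor out $V_0$ and an $\F_\ell$-hyperplane of $V_0'$ not containing $v'$. This proves \eqref{eq:detect1}.

For \eqref{eq:detect2}, follow this by the move with $A=B=Z\times N$, with $\alpha$ the reduction to $\Z/\ell\times N$, and with $\beta$ the identity.
\end{proof}

\subsection{Recycling}
Put
\[W=R_{2s}(1),\qquad T=R_s(0),\qquad Q=R_s(1),\qquad Y=(W\oplus T)\rtimes Q,\]
where $y\in Q$ acts by $(w,\tau)\mapsto(w+\ell^{s+1}y\tau,\ \tau)$. The group $C$ acts on $Y$ by automorphisms. The next lemma uses a copy of $W$ to make a new copy of $W$, while keeping the half $Q\cong\ell^sW$ of the old one.

\begin{lemma}\label{lem:recycle}
Let $E\ge1$ and $\Sigma=\{0\}\cup\{(\tau_1,\dots,\tau_E)\in T^E:\sum_j\tau_j\ne0\}$. For every position $[N,H,L]$ over $C$,
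\[(\Gamma\times W)^E\cdot[N,H,L]\Rightarrow[Y^E\rtimes N,\ T^E\times H,\ \Sigma\times L].\]
\end{lemma}

\begin{proof}
Identify the given copies of $W$ with $\OO\theta/\ell^{2s}\OO\theta$, and identify $y\in Q$ with $\ell^sy\theta$. Then $(\Gamma\times W)\rtimes C$ acts on $M_1=\Lambda\otimes_\OO R_{2s}(1)$. Define
\[\Psi:M_1\to W\oplus T,\qquad\Psi(m)=\bigl(\phi(m),\ \phi(\theta m)\bmod\ell^s\bigr).\]
This map is onto by Lemma~\ref{lem:hensel}(b). It is $C$-equivariant because $\phi$ is $C$-invariant on $\Lambda$ and ${}^c\theta=c\theta$. It is $Q$-equivariant because
\[\exp(\ell^{s+1}y\theta)\equiv1+\ell^{s+1}y\theta\pmod{\ell^{2s}}.\]

Apply Lemma~\ref{lem:module} to $\Psi^E:M_1^E\to(W\oplus T)^E$, with $N_1=Q^E\rtimes N$ and $V_0=T^E$. Settled elements satisfy \eqref{eq:settled}. A live element centralizes $(\Gamma\times W)^E$. So it suffices to move each $(m_1,\dots,m_E)\in M_1^E$ by this group into $(\Psi^E)^{-1}(\Sigma)$.

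By Lemma~\ref{lem:hensel}(b), each $m_j$ can be moved independently so that $\Psi(m_j)=(0,\tau_j)$. If $m_j\in\ell^sM_1$, then $\tau_j=0$. Otherwise $m_j$ has valuation $i<s$, and we can arrange $\tau_j\equiv\ell^ia\pmod{\ell^{i+1}}$ for any $a\in\F^\times$. In that case at least two values of $\tau_j$ are available. Hence either all $\tau_j$ vanish, or their sum can be made nonzero.
\end{proof}

\subsection{Accumulation}
Let $Z=\Z/\ell^s$ and $\Xi=\Delta(R_s)^s\rtimes Z$, where $z\in Z$ acts by $\delta_{(1+\ell)^z}$. Let $C$ act on $\Xi$ through $\delta$ on $\Delta(R_s)^s$, and trivially on $Z$. Put $\PP_0=[C,C,\{1\}]$ and, for $i\ge1$,
\[\PP_i=[\Xi^i\rtimes C,\ Z^i\times C,\ L_i],\qquad L_i=\{0\}\cup\{(z_1,\dots,z_i)\in Z^i:z_i\ne0\}.\]

\begin{lemma}\label{lem:accumulate}
With $E=12s$, we have $(\Gamma^{20s}\times W^E)\cdot\PP_i\Rightarrow W^E\cdot\PP_{i+1}$ for all $i\ge0$.
\end{lemma}

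\begin{proof}
Write $\PP_i=[N,H,L]$. First apply Lemma~\ref{lem:recycle}, using $12s$ copies of $\Gamma$.

On $Y^E\rtimes N$, let $\rho_1$ be the sum of the $T$-coordinates. Let $\rho_2$ be the coordinate $z_i\in Z\subseteq R_s$, or $0$ if $i=0$. These are homomorphisms, and they do not both vanish at a nontrivial element of $\Sigma\times L$. Apply \eqref{eq:detect2}, using $6s$ copies of $\Gamma$. We reach a position
\[[Z\times(Y^E\rtimes N),\ Z\times T^E\times H,\ L'].\]
If $z$ denotes the new $Z$-coordinate, then every live element either lies in the new factor $Z$ or has $z$ a unit.

Define a homomorphism to $R_s^\times$ by
\[\kappa(x)=\lambda(x)(1+\ell)^{z(x)}.\]
We adjoin $s$ copies of $\Delta(R_s)$, acted on through $\kappa$. By \eqref{eq:twosteps}, this amounts to adjoining $2s$ modules $V$ of rank $1$ or $3$ in succession. For each we use Lemma~\ref{lem:adjoin} with $f=f'=s$ and $V_0=0$. The map $\sigma$ onto $Q^6\rtimes C$ comes from six copies of $Y$ not yet used, through the quotient $Y\to Q$. Passing to $N_1$ replaces these six copies by $W\oplus T$.

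We check the hypotheses at each step.
\begin{itemize}
\item If $h$ is settled, then $\kappa(h)^j-1$ is a unit for $j=1,2,3$ by \eqref{eq:units}. So \eqref{eq:settled} holds.
\item If $h$ is live and lies in the new factor $Z$, then it centralizes $Q^6$. So (i) holds.
\item If $h$ is live and $z(h)$ is a unit, then $\kappa(h)^j-1$ generates $\ell R_s$ for $j=1,2,3$, because $\ell\ge5$. So (ii) holds.
\end{itemize}

These steps use $2s$ copies of $\Gamma$ and all $12s$ copies of $Y$. The resulting group is $((W\oplus T)^E\times\Xi^{i+1})\rtimes C$, with distinguished subgroup $T^E\times Z^{i+1}\times C$. Factor out the central subgroup $T^E$. A live element with $z=0$ is trivial, so the image of $L'$ lies in $L_{i+1}$. Enlarging the live set gives $W^E\cdot\PP_{i+1}$.
\end{proof}

\subsection{The $\ell$-move}
Since $\Gamma\le\Delta(\K_e)^b$ is $C$-invariant, an elementary move leads from $\mathcal S(e,50bs^2)$ to $\Gamma^{50s^2}\cdot\PP_0$. By Corollary~\ref{cor:adjoin}(a), we make $W^{12s}$ from $24s^2$ copies of $\Gamma$. We then apply Lemma~\ref{lem:accumulate} $s$ times, using $20s^2$ copies, and discard $W^{12s}$. This leaves $\Gamma^{6s^2}\cdot\PP_s$. Finally we apply \eqref{eq:detect1} with $\rho=(z_s,0)$, and discard the remaining copies of $\Gamma$.

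The group is now
\[\Delta(R_s)^{s^2}\rtimes H,\qquad H=\Z/\ell\times Z^s\times C.\]
Let $\lambda'$ be its projection onto $\Z/\ell\times C$, which we identify with $C_{e\ell}$. By \eqref{eq:detect1}, $\lambda'$ is nontrivial on every settled element and on every nontrivial live element. So, enlarging the distinguished subset, we reach the following position \emph{over $C_{e\ell}$}:
\[\mathcal Q=[\Delta(R_s)^{s^2}\rtimes H,\ H,\ \{1\}].\]
All the moves so far compose to an $\ell$-move. Note that each $h\in H$ acts on each factor $\Delta(R_s)$ as some $\delta_u$ with $u\equiv\lambda(h)\pmod\ell$.

\subsection{The $3$-move}
From here on, positions are over $C_{e\ell}$, and ``settled'' refers to $\lambda'$.

For $j\ge0$ let $\Delta_j=\delta_{\ell^j}(\Delta(R_s))$. If $3j<s$, the rule
\[\delta_{\ell^j}(y)\mapsto y\bmod\ell\]
is a well-defined surjection $\Delta_j\to\Delta(\F)$. Indeed, all coordinates of an element of $\ker\delta_{\ell^j}$ lie in $\ell^{s-3j}R_s\subseteq\ell R_s$. This surjection commutes with the maps $\delta_u$, and its kernel contains $\Delta_{j+1}$. There are $\lceil s/3\rceil$ such values of $j$.

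Apply Proposition~\ref{prop:universal} again, now with $K=\F$, $r=3$, the trivial module $J=\F_3$, and the same $t$. We get a $C$-invariant subgroup $\Gamma'\le\Delta(\F)^b$ and an $\F_3[\Gamma'\rtimes C]$-module $M_3$ with a nonzero $C$-invariant functional. Every subspace of $M_3$ of dimension at most $t$ can be moved by $\Gamma'$ into the kernel of this functional. Put $c_0=\lfloor s^2/(2b)\rfloor$.

Suppose that $3j<s$ and that we have reached
\begin{equation}\label{eq:stage}
\bigl[(\Delta(\K_{e\ell})^{jc_0}\times\Delta_j^{s^2})\rtimes H,\ H,\ \{1\}\bigr],
\end{equation}
with $H$ acting on $\Delta(\K_{e\ell})$ through $\lambda'$. For $j=0$ this is $\mathcal Q$. The group in \eqref{eq:stage} maps onto $\Delta(\F)^{s^2}\rtimes C$, and $H$ maps onto $C$. Pass to the preimage of $(\Gamma')^{2c_0}\rtimes C$.

Now apply Lemma~\ref{lem:tensor} once for each of the $2c_0$ factors $\Gamma'$. The current group acts on $M_3$ through the corresponding quotient $\Gamma'\rtimes C$, and $N_1$ is the preimage of $C$. For $V$ take alternately the modules $V_1$ and $V_2$ of \eqref{eq:twosteps}, with $R=\K_{e\ell}$ and $\kappa=\lambda'$. Their dimensions over $\F_3$ are at most $3e\ell\le t$. Settled elements have no eigenvalue $1$ on them, because $e\ell$ is coprime to $6$. So the lemma applies.

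These steps adjoin $c_0$ further copies of $\Delta(\K_{e\ell})$, and the resulting group still contains $\Delta_{j+1}^{s^2}$. Passing to a subgroup gives \eqref{eq:stage} with $j+1$ in place of $j$.

When $j=\lceil s/3\rceil$, discard $\Delta_j^{s^2}$. The subgroup $H\cap\ker\lambda'$ is then central, and we factor it out. The result is $\mathcal S(e\ell,\lceil s/3\rceil c_0)$. Every move in this subsection is a split $3$-move, hence so is their composite. This proves Proposition~\ref{prop:round}, and with it Theorems~\ref{thm:main} and~\ref{thm:fields} and Corollary~\ref{cor:graphs}. \qed

\end{document}
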